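\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qtr}{\mathbb{Q}^{\mathrm{tr}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ab}{\mathrm{ab}}
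\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\title[Totally real density of Galois images]{Totally real Zariski density of the Galois representations attached to points of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a number field point of an arbitrary Shimura variety, with Mumford--Tate group $M$ and canonical $\ell$-adic representation $\rho_\ell$. We prove that no open subgroup of the image of $\rho_\ell$ lies in a proper algebraic subgroup of $M$ defined over a totally real field. Hence a Galois-invariant class with totally real Betti coordinates is a combination of Hodge classes, and the homomorphism $\rho_\ell$ determines the point. The proof is a transcendence argument on a Hecke orbit. It uses no abelian varieties, and it applies to the types $E_6$, $E_7$ and mixed $D_n$ and to all their products.
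\end{abstract}

\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum for which $Z_G(\QQ)$ is discrete in $Z_G(\A_f)$. A point $x\in X$ puts a Hodge structure $V_x$ on every $\QQ$-representation $V$ of $G$, and these Hodge structures are governed by the Mumford--Tate group $M_x\subset G$. We call $x$ \emph{algebraic} if the point $[x,1]$ of the Shimura variety is defined over $\Qb$. The theory of canonical models then gives, for a suitable number field $k$ and every prime $\ell$, a homomorphism
\[
\rho_{x,\ell}\colon \Gal(\Qb/k)\to G(\QQ_\ell).
\]
Following Deligne, one expects (when the weight is rational) that $V_x$ and the $\rho_{x,\ell}$ are the realizations of a motive. Outside abelian type this is open, and the relations that a motive would impose among its realizations have to be proved directly.

Klevdal and Patrikis \cite{KP} did this for the relation between different primes $\ell$: they showed that the adjoint representations form a compatible system. This paper concerns the relation between a single $\rho_{x,\ell}$ and the Hodge structure. An open subgroup of the Galois group maps into $M_x(\QQ_\ell)$, and the Mumford--Tate conjecture, as formulated for Shimura varieties by Ullmo and Yafaev \cite{UY}, predicts that its image is Zariski-dense. For a pair of points the conjecture includes the analogue of Faltings's isogeny theorem. We prove density with respect to subgroups defined over the field $\Qtr\subset\RR$ of totally real numbers. Fix any embedding $\Qtr\to\Qb_\ell$.

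\begin{thm}[See Theorem \ref{mainthm}]\label{introthm}
Let $x\in X$ be algebraic, let $\ell$ be any prime, and let $H$ be an algebraic subgroup of $G_{\Qtr}$. Then $\rho_{x,\ell}$ maps an open subgroup of $\Gal(\Qb/k)$ into $H(\Qb_\ell)$ if and only if $H$ contains $(M_x)_{\Qtr}$.
\end{thm}

\begin{cor}\label{introcor}
Let $x,x'\in X$ be algebraic, and let $V$ be a $\QQ$-representation of $G$.
\begin{enumerate}
\item A vector of $V\otimes\Qtr$ whose image in $V\otimes\Qb_\ell$ is fixed under $\rho_{x,\ell}$ by an open subgroup is a $\Qtr$-linear combination of Hodge classes of $V_x$. A $\QQ$-subspace $W\subset V$ is a sub-Hodge structure if and only if $W\otimes\QQ_\ell$ is stable under an open subgroup.
\item Suppose that $\rho_{x',\ell}=g\rho_{x,\ell}g^{-1}$ on an open subgroup, for some $g\in G(\Qtr)$. Then $x'=gx$, and $V_x\cong V_{x'}$ as $\QQ$-Hodge structures. In particular the homomorphism $\rho_{x,\ell}$ determines $x$.
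\end{enumerate}
\end{cor}

\begin{rmk}
\begin{enumerate}
\item Theorem \ref{introthm} falls short of the Mumford--Tate conjecture. It reduces the conjecture at $x$ to a rationality statement: that the Lie algebra of the $\ell$-adic monodromy group is spanned by vectors of $\Lie(G)\otimes\Qtr$. We do not prove that statement, nor Corollary \ref{introcor}(2) for arbitrary $g\in G(\QQ_\ell)$, and we construct no motives. Remark \ref{obstruction} explains where the argument stops.
\item For abelian varieties, Faltings \cite{Fal} proved Corollary \ref{introcor} for classes in $\mathrm{End}(H^1)$ and for isomorphisms of Tate modules, with arbitrary $\ell$-adic coefficients. Many cases of the Mumford--Tate conjecture have been deduced from his theorem; see \cite{Pink98}, \cite{Com}. Here the tensors may have any degree. The closest antecedent that we know is \cite[\S 3]{XY}, where Xie and Yang use equidistribution of torsion points to show that a Galois-equivariant map between the Betti lattices of two abelian varieties is holomorphic. They too confine a Galois-stable set of algebraic points to a real submanifold. Hecke orbits have unbounded height, so we need a different way to exploit this.
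\item In non-abelian type, the compatibility theorem of \cite{KP} has been extended to $F$-isocrystals in \cite{HKKP} and to non-adjoint groups in \cite{Pat}. Bakker, Shankar and Tsimerman \cite{BST} prove semisimplicity of Frobenius and an isogeny theorem for ordinary points over finite fields. Over number fields, Hilbert irreducibility produces points with large Galois image (see \cite{CK}). Theorem \ref{introthm} holds at every point and every $\ell$, with no condition on the real rank.
\end{enumerate}
\end{rmk}

We now outline the proof, taking $G=M_x$ simple and adjoint and $H\neq G$ defined over $\QQ$. Totally real coefficients are handled by restriction of scalars. If $H$ is a torus, we use the Tate--Faltings argument, with heights controlled by $p$-adic Hodge theory as in \cite{Kos} and \cite{PST}. Otherwise $H$ has a nontrivial normal subgroup $N$ that is semisimple or unipotent. The translates of $[x,1]$ by $N(\QQ_\ell)$ form a Galois-stable set. Since $N$ is defined over $\QQ$, this set lies on finitely many $N(\RR)$-orbits, which it fills very finely.

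The main point is that the same remains true on the covers whose level at $\ell$ shrinks down to a compact open subgroup of $H(\QQ_\ell)$. Passing to the $m$-th cover does not enlarge the set or the orbits, while the number of modular forms of size polynomial in $m$ grows exponentially. The normality of monodromy groups shows that exponentially many of these forms stay independent on $N(\RR)x$. We therefore find one that vanishes on a large part of the Hecke orbit but not on $N(\RR)x$. A Schwarz lemma and the product formula then force it to vanish on the whole Hecke orbit, a contradiction.

This last step is Schneider's method of extrapolation. Hecke translates were used as a supply of algebraic points in the proof of the Mahler--Manin conjecture \cite{BDGP}, and transcendence proofs of isogeny theorems go back to \cite{CC}. The group-theoretic and analytic estimates are collected in \S\ref{abstract}, and they are applied in \S\ref{shimura}.

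\subsection{Notation}
Number fields are subfields of $\Qb\subset\CC$, and $\Gamma_k=\Gal(\Qb/k)$. The letters $C$ and $c$ denote positive constants, large and small respectively, whose values may change at each occurrence. They may depend on the groups, the point $x$ and the other fixed choices, but never on the integers $m$, $n$, $n_0$ or on variable points and group elements.

\section{Abstract arguments: congruence subgroups and dense subgroups}\label{abstract}

Let $F$ be a totally real number field and $\lambda$ a place of $F$ above $\ell$. Let $\bG$ be a nontrivial adjoint semisimple $F$-group that splits over $F_\lambda$, and put $G=\Res_{F/\QQ}\bG$ and $\mathfrak g=\Lie(\bG)\otimes_F F_\lambda$. Fix a lattice in $\mathfrak g$ and a large integer $r_1$, and let
\[
K=\{g\in\bG(F_\lambda): \Ad(g)\equiv 1 \bmod \ell^{r_1}\}.
\]
The logarithm maps $K$ bijectively onto a lattice $\Lambda\subset\mathfrak g$, and $\exp(\ell^j\Lambda)$ is the congruence subgroup of level $\ell^{r_1+j}$.

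Fix a compact symmetric generating set $\mathcal S=K\mathcal SK\supset K$ of $\bG(F_\lambda)$. Let $|g|$ be the word length, with $|g|=0$ for $g\in K$. It is subadditive and $K$-bi-invariant, and the Cartan decomposition gives $|g|\le C(1+\log\|\Ad g\|)$. For $m\ge1$ define the open normal subgroup
\[
K_m=\bigcap_{|g|\le m}gKg^{-1}\subset K .
\]

\begin{lem}\label{congruence}
Let $B=\#(\mathcal S/K)$.
\begin{enumerate}
\item There are at most $B^m$ cosets $gK$ with $|g|\le m$, and $[K:K_m]\le e^{Cm}$.
\item There are $g_1,\dots,g_s$ with $s\le Cm$ and $|g_i|\le m$ such that the groups $U_i=K\cap\bigcap_{j\le i}g_jKg_j^{-1}$ satisfy $U_s=K_m$ and $[U_{i-1}:U_i]\le B$.
\item Let $\bH\subset\bG$ be an algebraic subgroup, let $J=K\cap\bH(F_\lambda)$, and let $\gamma\in K\setminus J$. Then the powers of $\gamma$ represent at least $ce^{cm}$ elements of $K/JK_m$.
\end{enumerate}
\end{lem}

\begin{proof}
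We have $K_m=\exp(\Lambda_m)$ with $\Lambda_m=\bigcap_{|g|\le m}\Ad(g)\Lambda$. Every nonzero vector of $\mathfrak g$ has a conjugate with a nonzero component in a root space of a split maximal torus, so its orbit is unbounded. Hence $\bigcap_m\Lambda_m=0$, and by compactness $\Lambda_{m_0}\subset\ell\Lambda$ for some $m_0$. Also $\Lambda_1\supset\ell^b\Lambda$ for some $b$. Since $\Lambda_{m+m'}=\bigcap_{|g|\le m}\Ad(g)\Lambda_{m'}$, induction gives
\begin{equation}\label{sandwich}
\ell^{bm}\Lambda\subset\Lambda_m\subset\ell^{\lfloor m/m_0\rfloor}\Lambda .
\end{equation}
Part (1) follows.

For (2), list the cosets $gK$ with $|g|\le m$ in order of increasing length, and consider the pointwise stabilizers of the initial segments of the list. Each coset other than $K$ lies in $g'\mathcal S$ for an earlier coset $g'K$, and the stabilizer of $g'K$ permutes the $B$ cosets in $g'\mathcal S$. So each stabilizer has index at most $B$ in the preceding one. Keep only the cosets at which the stabilizer shrinks. There are at most $\log_2[K:K_m]$ of them.

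For (3), the element $\xi=\log\gamma$ is not tangent to $\bH$. Choose a regular function $P$ on $\bG_{F_\lambda}$ that vanishes on $\bH$ and has $dP_1(\xi)\ne0$. Then $|P(\gamma^t)|_\ell\ge c|t|_\ell$ for all small $t\in\ZZ_\ell$, whereas $|P|_\ell\le C\ell^{-m/m_0}$ on $JK_m$ by \eqref{sandwich}. So the subgroup $\{t\in\ZZ_\ell:\gamma^t\in JK_m\}$ has index at least $c\ell^{m/m_0}$.
\end{proof}

\begin{defn}\label{admissible}
A homomorphism $\nu\colon\bN\to\bG$ of $F$-groups is \emph{admissible} if its kernel is finite, $\bN$ is nontrivial, and $\bN$ is either a vector group or a simply connected semisimple group that splits over $F_\lambda$.
\end{defn}

For the rest of this section fix an admissible $\nu$ and a compact open subgroup $K^\lambda$ of the group of finite adelic points of $\bG$ away from $\lambda$. Put
\[
N_\infty=\bN(F\otimes_\QQ\RR),\qquad \Delta=\{\delta\in\bN(F):\nu(\delta)\in K^\lambda\},
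\]
and write $|\delta|$ for the length of $\nu(\delta)$ in $\bG(F_\lambda)$. The Lie group $N_\infty$ is connected. Choose a basis of $\Lie N_\infty$ and let $Q_r$ be the closed cube of radius $r$ about $0$. Given $r_0>0$, we fix $r\le r_0/4$ so small that $\exp$ is a diffeomorphism near $Q_{3r}$ and $\exp(Q_r)\exp(Q_r)\subset\exp(Q_{3r})$. For $v\in N_\infty$, let $t(v)$ be the least number of elements of $\exp(Q_r)$ with product $v$.

\begin{lem}\label{net}
There is $\theta>0$ such that, for all large $n$, the set
$\{\xi\in Q_r: \exp\xi\in\Delta,\ |\exp\xi|\le n\}$ is $\exp(-n^\theta)$-dense in $Q_r$.
\end{lem}

\begin{proof}
Suppose that $\bN=\mathbb G_a^e$. For a fixed nonzero ideal $\mathfrak a$ and all $j\ge1$, the group $\Delta$ contains $(\lambda^{-j}\mathfrak a)^e$, whose elements have length at most $Cj$. A fractional ideal $\mathfrak b$ has covering radius at most $C\,\mathrm N(\mathfrak b)^{1/[F:\QQ]}$ in $F\otimes\RR$. So any $\theta<1$ works.

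For semisimple $\bN$ we use the Solovay--Kitaev argument (see \cite{DN}). Give $N_\infty$ a left-invariant Riemannian metric. Say that $(\epsilon,n)$ is good if every element of $\exp(Q_r)$ is within $\epsilon$ of some $\delta\in\Delta$ with $|\delta|\le n$. By strong approximation \cite[Theorem 7.12]{PR}, $\Delta$ is dense in $N_\infty$, so every $\epsilon>0$ belongs to a good pair.

Let $(\epsilon,n)$ be good with $\epsilon$ small, and write $v\in\exp(Q_r)$ as $\delta\exp(\xi)$ with $|\delta|\le n$ and $\xi=O(\epsilon)$. Since $\Lie N_\infty$ has a basis consisting of brackets, $\xi$ is a sum of $\dim N_\infty$ terms $[a_i,b_i]$ with $a_i,b_i=O(\epsilon^{1/2})$. Choose $\alpha_i,\beta_i\in\Delta$ of length at most $n$ within $\epsilon$ of $\exp a_i$ and $\exp b_i$. Then
\[
\prod_i\alpha_i\beta_i\alpha_i^{-1}\beta_i^{-1}=\exp\big(\xi+O(\epsilon^{3/2})\big).
\]
Hence $(\epsilon^{5/4},Cn)$ is good. Iterating, $(\epsilon^{(5/4)^j},C^jn)$ is good for every $j$, which proves the lemma.
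\end{proof}

\begin{lem}\label{schwarz}
Let $\varphi\colon N_\infty\to\CC$ be such that, for every $v\in N_\infty$, the function $\xi\mapsto\varphi(v\exp\xi)$ extends holomorphically to the complex polydisc of radius $r_0$ and is bounded there by $1$. Suppose that $n$ is large and that $\varphi(\delta)=0$ for all $\delta\in\Delta$ with $|\delta|\le n$. Then
\[
|\varphi(v)|\le\exp\big(-e^{\,n^\theta/3-Ct(v)}\big)\qquad\text{for all }v\in N_\infty .
\]
Neither $C$ nor the lower bound required of $n$ depends on $\varphi$.
\end{lem}

\begin{proof}
Put $\epsilon=\exp(-n^\theta)$, and let $P$ be the Taylor polynomial of $\varphi\circ\exp$ of total degree $T$. By Cauchy's inequalities, $|\varphi\circ\exp-P|\le2^{-T}$ on $Q_r$. Markov's inequality bounds the partial derivatives of $P$ on $Q_r$ by $r^{-1}T^2\sup_{Q_r}|P|$. Lemma \ref{net} therefore gives
\[
\sup_{Q_r}|P|\le2^{-T}+C\epsilon T^2\sup_{Q_r}|P| .
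\]
Taking $T=\lfloor c\epsilon^{-1/2}\rfloor$, we obtain $|\varphi|\le3\cdot2^{-T}\le\exp(-e^{n^\theta/3})$ on $\exp(Q_r)$.

Next apply the two-constants theorem in each variable in turn. It gives $\beta\in(0,1)$ such that a holomorphic function bounded by $1$ on the polydisc, and by $\eta\le1$ on $Q_r$, is bounded by $\eta^\beta$ on $Q_{3r}$. Thus a bound $\eta$ for $|\varphi|$ on $v\exp(Q_r)$ gives the bound $\eta^\beta$ on $vv'\exp(Q_r)$ for every $v'\in\exp(Q_r)$. Use this $t(v)$ times.
\end{proof}

The bound of Lemma \ref{schwarz} deteriorates with $t(v)$. The next lemma shows that, modulo an arithmetic group, this happens only far out in the cusps of $G$. For $g\in G(\RR)$, let $\|g\|\ge1$ be the operator norm of $\Ad g$.

\begin{lem}\label{reduction}
Let $\Delta_0\subset\bN(F)$ and $\Gamma\subset G(\QQ)$ be arithmetic subgroups. Every coset in $\Delta_0\backslash N_\infty$ contains an element $v$ such that
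\[
t(v)\le C\big(1+\log\|\gamma\,\nu(v)\|\big)\qquad\text{for all }\gamma\in\Gamma .
\]
\end{lem}

\begin{proof}
For a vector group the quotient is compact and there is nothing to prove. Let $\bN$ be semisimple; we omit $\nu$ from the notation. By reduction theory \cite[\S\S12--13]{Bor} we may take $v=qab$, where $q$ lies in a fixed finite subset of $\bN(F)$, $a$ lies in the real identity component of a maximal $\QQ$-split torus of $\Res_{F/\QQ}\bN$, and $b$ lies in a fixed compact set. Then $t(v)\le C(1+\log\|a\|)$.

Fix a $\QQ$-basis of $\Lie G$ consisting of weight vectors for this torus. One basis vector $e$ has $a$-eigenvalue at least $c\|a\|$, so $v^{-1}qe$ has norm at most $C/\|a\|$. On the other hand $v^{-1}qe=(\gamma v)^{-1}(\gamma qe)$, and $\gamma qe$ is a nonzero vector of a fixed lattice. So this norm is at least $c/\|\gamma v\|$. Hence $\|a\|\le C\|\gamma v\|$.
\end{proof}

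\section{The case of Shimura varieties}\label{shimura}

\subsection{Canonical models and Galois representations}\label{galois}
Let $(G,X)$ be a Shimura datum with $Z_G(\QQ)$ discrete in $Z_G(\A_f)$, and let $\Sh=\varprojlim\Sh_U$ be the canonical model (\cite{Del}, \cite{Mil}). For neat $U$, the map $\Sh\to\Sh_U$ is a pro-\'etale Galois cover with group $U$ \cite[Lemma 2.1]{UY}. Let $z\in\Sh(\Qb)$, and let $k$ be a number field containing the reflex field over which the image of $z$ in $\Sh_U$ is defined. The formula
\[
\sigma(z)=z\cdot\rho_z(\sigma)
\]
defines a homomorphism $\rho_z\colon\Gamma_k\to U$. This is the specialization of the local system of \cite[\S3.1]{KP}. For algebraic $x\in X$, we write $\rho_x=\rho_{[x,1]}$, and $\rho_{x,\ell}$ for its component at $\ell$.

After restriction to an open subgroup, $\rho_x$ is independent of $U$ and compatible with morphisms of Shimura data, by functoriality of canonical models. The pair $(M_x,M_x(\RR)x)$ is a Shimura datum, and its centre again satisfies the discreteness condition, since it is compact over $\RR$ modulo $Z_G$. Its Shimura varieties map to those of $(G,X)$ with finite fibres, so $x$ is algebraic for this datum too. In particular $\rho_x$ maps an open subgroup into $M_x(\A_f)$.

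We will reduce the main theorem to the following situation.

\begin{assumption}\label{standing}
The data $F,\lambda,\bG,G,K,K^\lambda$ are as in \S\ref{abstract}, $(G,X)$ is a Shimura datum, and $x\in X$ is algebraic. The projection $G_F\to\bG$ maps $(M_x)_F$ onto $\bG$.
\end{assumption}

\textbf{Assumption \ref{standing} is in force until \S\ref{conclusion}.} The group $K_0=K\times K^\lambda$ is neat. Put $S=\Sh_{K_0}$ and $y=[x,1]$. Let $k$ be a sufficiently large totally imaginary number field as above, and let $\rho_\lambda\colon\Gamma_k\to K$ be the component of $\rho_y$ at $\lambda$. We regard $\bG(F_\lambda)$ as a subgroup of $G(\A_f)$.

\begin{lem}\label{free}
Let $U\subset G(\A_f)$ be compact open and $g,g'\in G(\A_f)$. Then $yg$ and $yg'$ have the same image in $\Sh_U$ if and only if $gU=g'U$.
\end{lem}

\begin{proof}
It suffices to show that an element $\gamma\in G(\QQ)=\bG(F)$ fixing $x$ is trivial. Such a $\gamma$ centralizes $M_x$, hence also the image $\bG$ of $(M_x)_F$, and $\bG$ is adjoint.
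\end{proof}

\subsection{Metrics and heights}\label{heights}
Let $\omega$ be the canonical bundle. The maps in the tower are \'etale, so $\omega$ is $G(\A_f)$-equivariant, and we use this to identify $\omega_z$ with $\omega_{zg}$. A power $L$ of $\omega$ extends to an ample line bundle on the Baily--Borel compactification $S^*$. The pair $(S^*,L)$ is defined over $k$, and Hecke correspondences extend to it (\cite[12.3--12.4]{Pink90}). Replacing $L$ by a power, we fix sections
\[
f_1,\dots,f_b\in H^0(S^*_k,L)
\]
that vanish on the boundary and define an embedding of $S$ in projective space. We number them so that $f_1(y)\neq0$.

At the finite places $w$ of $k$, we metrize $L$ using a projective model of $(S^*,L)$ over $\mathcal O_k$. At each infinite place $S$ is again a Shimura variety (\cite{Mil}), and we use the metric induced by the Bergman metric of the universal cover. We write $\|\cdot\|_{z,w}$ for the resulting norm on $L_z$, where $z$ is a point of any cover of $S$, and we omit $z$ when it is clear. For the place of the given embedding $k\subset\CC$ we also omit $w$. Let $h$ be the absolute logarithmic height defined by these metrics.

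\begin{lem}\label{metrics}
\begin{enumerate}
\item There are constants $c_w\ge0$, zero for infinite $w$ and for almost all finite $w$, such that for all $g\in\bG(F_\lambda)$, all points $z$ of $\Sh$, and all nonzero $s\in L_z$,
\[
\big|\log\|s\|_{zg,w}-\log\|s\|_{z,w}\big|\le c_w|g| .
\]
In particular $h(yg)\le C(1+|g|)$.
\item Each $\|f_i\|_w$ is bounded, and it is bounded by $1$ for almost all $w$. If $z_0\in S(\CC)$ is fixed and $d$ is the Bergman distance on its connected component, then on that component
\[
\|f_1(z)\|\le C\exp\big(-ce^{\,c\,d(z,z_0)}\big).
\]
\item A subset of $S(k)$ on which $h$ is bounded above is finite.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), elements of $K$ act isometrically, so it is enough to treat representatives of the finitely many double cosets in $\mathcal S$. \'Etale maps preserve the Bergman metric. At the finite places we are comparing two model metrics on one line bundle over the projective variety $\Sh^*_{K_0\cap gK_0g^{-1}}$. These differ by bounded factors and agree at almost all places.

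Part (2) is clear at finite places. At an infinite place take a smooth toroidal compactification with normal crossings boundary. There $L$ is a power of the logarithmic canonical bundle, and its metric has logarithmic singularities \cite[Theorem 3.1, Proposition 3.4]{Mum}. In a small chart where the boundary is $q=q_1\cdots q_j=0$, each $f_i$ is divisible by $q$, so $\|f_i\|\le C|q|^{1/2}$. Holomorphic maps decrease the Kobayashi distance, which on $S(\CC)$ is comparable to $d$. Comparing with the punctured polydisc gives $d(z,z_0)\le C(1+\log\log|q|^{-1})$, and (2) follows.

Part (3) is Northcott's theorem for metrics with logarithmic singularities \cite[\S3]{Fal}.
\end{proof}

\subsection{The toral case}
We need the Hodge--Tate comparison for general Shimura varieties (\cite[Theorem 1.2]{DLLZ}, \cite[\S4.2]{RC}), in the following form. Fix an embedding $\Qb\to\CC_p$ inducing a place $w$ of $k$, and a trivialization of $\ZZ_p(1)$. For $z\in\Sh(\Qb)$, the representation $\Ad\circ\rho_{z,p}$ is Hodge--Tate at this embedding. Let $\mathfrak u_z\subset\Lie(G)\otimes\CC_p$ be the smallest nonzero step of its Hodge--Tate filtration. Then there are isomorphisms from the tangent spaces,
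\[
\iota_z\colon T_z\otimes\CC_p\xrightarrow{\ \sim\ }\mathfrak u_z,\qquad\text{with}\qquad\iota_{zg}=\Ad(g_p)^{-1}\circ\iota_z\quad\text{for }g\in G(\A_f).
\]
They are the fibres of an isomorphism of vector bundles on the toroidal compactification of infinite level at $p$, whose source is the logarithmic tangent bundle. That compactification is quasi-compact. Hence the metric on $\omega^{-1}$ obtained through $\det\iota_z$ from a fixed norm on $\bigwedge^{\dim S}\Lie(G)\otimes\CC_p$ differs from the model metric at $w$ by a bounded factor. Metrics of this kind are used in \cite{PST}.

\begin{prop}\label{toral}
The image of $\rho_\lambda$ is not contained in a split maximal torus of $\bG_{F_\lambda}$.
\end{prop}

\begin{proof}
Suppose it is, and choose $a$ in this torus with $a^j\notin K$ for all $j\ne0$. Then $a$ commutes with the image of $\rho_y$, so $\sigma(ya^j)=ya^j\rho_y(\sigma)$. Thus the points $ya^j$ define elements of $S(k)$, and the identifications $L_y=L_{ya^j}$ are defined over $k$. These elements of $S(k)$ are distinct by Lemma \ref{free}.

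Fix a nonzero $k$-rational $s\in L_y$, and consider $\log\|s\|_{ya^j,w}$ as a function of $j\in\ZZ$. It is constant when $c_w=0$. For each of the remaining places $w\nmid\ell$ it is bounded, since $\iota_{ya^j}=\iota_y$. For $w\mid\ell$, the map $\Ad(a)$ is an automorphism of the Galois representation $\Ad\circ\rho_{y,\ell}$. It therefore preserves $\mathfrak u_y$ and acts on $\det\mathfrak u_y$ by a scalar, so our function is linear up to a bounded error. Summing over $w$, we find $h(ya^j)=\alpha j+O(1)$ for some $\alpha\in\RR$. This is bounded above for infinitely many $j$, contradicting Lemma \ref{metrics}(3).
\end{proof}

\subsection{Construction of auxiliary forms}
Let $\bH\subset\bG$ be an $F$-subgroup and $J=K\cap\bH(F_\lambda)$. For $m\ge1$ consider the finite \'etale cover
\[
S_m=\Sh_{JK_m\times K^\lambda}\longrightarrow S .
\]
Its fibre over the image of $y$ consists of the distinct points $y\kappa$, for $\kappa\in K/JK_m$.

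\begin{lem}\label{forms}
There are an integer $D\le Cm$, real numbers $a_w\ge0$ that are almost all zero and satisfy $\sum_wa_w\le Cm^2$, and a finite set $\mathcal F_m\subset H^0(S_{m,k},L^D)$, with the following properties.
\begin{enumerate}
\item The values of the elements of $\mathcal F_m$ span $\bigoplus_{\kappa\in K/JK_m}L^D_{y\kappa}$ over $\Qb$.
\item For all $\Phi\in\mathcal F_m$ and all $w$ we have $\|\Phi\|_w\le e^{a_w}$ everywhere. Moreover $\|\Phi\|\le e^{Cm^2}\|f_1\|$ on $S_m(\CC)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $g_i$ and $U_i$ as in Lemma \ref{congruence}(2). For monomials $P_1,\dots,P_s$ of degree $B$ in $f_1,\dots,f_b$, define sections on $\Sh$ by
\[
\Psi(z)=\prod_{i=1}^sP_i(zg_i),\qquad\Phi(z)=f_1(z)\sum_{j\in J/(J\cap K_m)}\Psi(zj).
\]
The section $\Psi$ is invariant under $K_m\times K^\lambda$, so $\Phi$ descends to $S_m$. It is a section of $L^D$ with $D=Bs+1$. Let $\mathcal F_m$ be the set of all such $\Phi$. The sum has at most $e^{Cm}$ terms, and each term is a product of at most $Cm$ translates of the $f_i$ by elements of length at most $m$. So (2) follows from Lemma \ref{metrics}(1),(2).

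For (1), multilinearity allows us to let the $P_i$ be arbitrary forms of degree $B$ with coefficients in $\Qb$. Fix $\kappa\in K$. By Lemma \ref{free}, the points $y\kappa\kappa'g_i\in S$ with $\kappa'\in U_{i-1}$ are indexed by $U_{i-1}/U_i$, so there are at most $B$ of them. Choose $P_i$, a product of linear forms, that is nonzero at $y\kappa g_i$ and vanishes at the others. Then $\Psi(y\kappa)\ne0$. If $\kappa'\in K\setminus K_m$, then $\kappa'\in U_{i-1}\setminus U_i$ for some $i$, and so $\Psi(y\kappa\kappa')=0$. Hence $\Phi$ is nonzero at $y\kappa$ and zero at the other points of the fibre.
\end{proof}

Now let $\nu\colon\bN\to\bG$ be admissible. Let $X^+$ be the connected component of $X$ containing $x$, put $\Gamma=G(\QQ)\cap G(\RR)^+\cap K_0$, and consider the real orbit
\[
Y=\nu(N_\infty)\,x\subset X^+ .
\]
We map $X^+$ to $S$ and to each $S_m$ by $z\mapsto[z,1]$.

\begin{lem}\label{monodromy}
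Suppose that $\bH$ contains no nontrivial normal subgroup of $\bG$. Then there is $\gamma\in\Gamma\setminus\bH(F)$ such that, for every $m$, the Zariski closure of the image of $Y$ in $S_{m,\CC}$ contains the points $[\gamma^jx,1]$ for all $j\in\ZZ$.
\end{lem}

\begin{proof}
Let $Z$ be the Zariski closure of the image of $Y$ in $S_\CC$. Since $Y$ is a connected real-analytic manifold, $Z$ is irreducible, and $Y$ lies in an irreducible analytic component $\widetilde Z$ of the preimage of $Z$ in $X^+$. The proof of Lemma \ref{free} shows that the nontrivial group $\nu(\bN(F))$ does not fix $x$, so $\dim Z>0$.

Let $\Pi$ be the stabilizer of $\widetilde Z$ in $\Gamma$; it is the monodromy group of the smooth locus of $Z$. Let $P\subset G$ be the identity component of its Zariski closure over $\QQ$. If $P$ were trivial, then $\Pi$ would be trivial by neatness, and the smooth locus of $Z$ would embed holomorphically in a bounded domain. So $P\neq1$. By the theorem of Deligne and Andr\'e \cite[Theorem 1]{And}, $P$ is normal in the generic Mumford--Tate group on $\widetilde Z$, and that group contains $M_x$. By Assumption \ref{standing}, the image of $P_F$ in $\bG$ is therefore a nontrivial normal subgroup. It is not contained in $\bH$, so we can choose $\gamma\in\Pi\setminus\bH(F)$.

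The image of $\widetilde Z$ in $S_m$ lies in a single irreducible component $Z_m$ of the preimage of $Z$. Since $Z_m\to Z$ is finite, the image of $Y$ is Zariski-dense in $Z_m$. Finally, $\gamma^jx\in\widetilde Z$ for all $j$.
\end{proof}

\subsection{Extrapolation along the Hecke orbit}

\begin{prop}\label{key}
Let $\bH\subset\bG$ be an $F$-subgroup with $\rho_\lambda(\Gamma_k)\subset\bH(F_\lambda)$. Suppose that the image of some admissible $\nu\colon\bN\to\bG$ is a normal subgroup of $\bH$. Then $\bH$ contains a nontrivial normal subgroup of $\bG$.
\end{prop}

\begin{proof}
Suppose not, and let $\gamma$ be given by Lemma \ref{monodromy}. We omit $\nu$ when elements of $N_\infty$ act on $X$.

\emph{Step 1: the points.} The group $N_\lambda=\nu(\bN(F_\lambda))$ is normalized by $J$, since conjugation by $\bH(F_\lambda)$ lifts to $\bN_{F_\lambda}$. Also $K\cap N_\lambda\subset J$. For $n\ge1$ define
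\[
\Sigma_n=\{yu:u\in N_\lambda,\ |u|\le n\}\subset S_m(\Qb).
\]
The point $yu$ depends only on the coset $u(K\cap N_\lambda)$, so $\#\Sigma_n\le B^n$, \emph{independently of $m$}. For $\sigma\in\Gamma_k$ we have $\rho_\lambda(\sigma)\in J$, and hence in $S_m$
\[
\sigma(yu)=y\rho_y(\sigma)u=y\cdot\rho_\lambda(\sigma)\,u\,\rho_\lambda(\sigma)^{-1}.
\]
Thus $\Sigma_n$ is $\Gamma_k$-stable. Its points have height at most $Cn$, by Lemma \ref{metrics}(1).

By finiteness of class numbers \cite[Theorem 5.1]{PR}, there are $u_1=1,u_2,\dots,u_e\in N_\lambda$ with $N_\lambda=\bigcup_i\nu(\Delta)\,u_i\,(K\cap N_\lambda)$. Define
\[
\pi_i\colon N_\infty\to S_m(\CC),\qquad\pi_i(v)=[vx,u_i].
\]
For $\delta\in\Delta$ we have
\begin{equation}\label{hecke}
\pi_i(\delta)=y\cdot\nu(\delta)_\lambda^{-1}u_i .
\end{equation}
So every $\Sigma_n$ lies in the union of the images of the $\pi_i$, and $\pi_i(\delta)\in\Sigma_n$ whenever $|\delta|\le n-C$. Moreover $\pi_i$ is left invariant under the arithmetic group
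\[
\Delta_i=\{\delta\in\Delta:u_i^{-1}\nu(\delta)_\lambda u_i\in K\},
\]
which does not depend on $m$.

\emph{Step 2: the forms and Liouville's inequality.} The points $[\gamma^jx,1]=y\gamma^{-j}$ lie in the fibre of $S_m\to S$ over $y$. By Lemma \ref{congruence}, their number $R$ satisfies $ce^{cm}\le R\le e^{Cm}$. Using Lemma \ref{forms}(1), choose $\Phi_1,\dots,\Phi_R\in\mathcal F_m$ whose restrictions to these $R$ points are linearly independent. We consider sections
\[
\Theta=\sum_{j=1}^R\epsilon_j\Phi_j,\qquad\epsilon_j\in\{0,1,-1\}\text{ not all zero}.
\]
By Lemma \ref{monodromy}, \emph{no such $\Theta$ vanishes on the image of $\pi_1$}, which is the image of $Y$.

By Lemma \ref{forms}(2), we have $\sum_w\log^+\sup\|\Theta\|_w\le Cm^2$ and $\|\Theta\|\le e^{Cm^2}\|f_1\|$. Suppose that $z\in\Sigma_n$ and $\Theta(z)\ne0$. Computing the height of $z$ with the vector $\Theta(z)\in L_z^D$ gives
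\[
-D\,h(z)=\sum_w\frac{[k_w:\QQ_w]}{[k:\QQ]}\cdot\frac1{[k(z):k]}\sum_{\tau}\log\|\Theta(\tau z)\|_w ,
\]
where $\tau$ runs over the $k$-embeddings of $k(z)$ in $\overline k_w$. Bound all the terms from above, except the one for the given embedding $k\subset\CC$. At that place all the conjugates $\tau z$ lie in $\Sigma_n$. We conclude:
\begin{equation}\label{liouville}
\text{either }\Theta|_{\Sigma_n}=0,\qquad\text{or}\qquad\max_{\Sigma_n}\|\Theta\|\ge e^{-Cm(m+n)} .
\end{equation}

\emph{Step 3: the initial zeros.} Let $n_0$ be large and put $m=C_1n_0$, where the integer $C_1$ is fixed so that $R\ge e^{n_0}B^{n_0}$. The $2^R$ sums of distinct $\Phi_j$ have values of norm at most $e^{Cn_0^2}$ at each of the at most $B^{n_0}$ points of $\Sigma_{n_0}$. The polydisc of possible values can be divided into at most $\exp(Cn_0^3B^{n_0})$ cells, each of diameter at most $e^{-n_0^3}$ in every coordinate. For large $n_0$ there are fewer than $2^R$ cells, so two of the sums fall in the same cell. Their difference $\Theta$ satisfies $\|\Theta\|\le e^{-n_0^3}$ on $\Sigma_{n_0}$. By \eqref{liouville}, it vanishes on $\Sigma_{n_0}$. We fix this $\Theta$.

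\emph{Step 4: extrapolation.} We show that if $n\ge n_0$ and $\Theta$ vanishes on $\Sigma_n$, then it vanishes on $\Sigma_{n+1}$.

Let $\Theta_i$ be the pullback of $\Theta$ under $X^+\to S_m(\CC)$, $z\mapsto[z,u_i]$. Fix a unit vector $s_0\in L_x^D$ and a number $A=e^{Cm^2}$, and define $\varphi_i\colon N_\infty\to\CC$ by
\[
(v^*\Theta_i)(x)=A\,\varphi_i(v)\,s_0 .
\]
The metric is invariant, so $A|\varphi_i(v)|=\|\Theta(\pi_i(v))\|$. The group $G(\CC)$ acts holomorphically on the compact dual of $X^+$ and on its canonical bundle. Hence, for a fixed small $r_0$, the expression $(\exp\xi)^*(v^*\Theta_i)(x)$ is holomorphic on the complex polydisc of radius $r_0$, with norm at most $C^D\sup\|\Theta\|$ there. If the constant in $A$ is large enough, then $\varphi_i$ satisfies the analytic hypothesis of Lemma \ref{schwarz}, and $|\varphi_i(v)|\le\|f_1(\pi_i(v))\|$.

By \eqref{hecke}, $\varphi_i(\delta)=0$ for $|\delta|\le n-C$. So Lemma \ref{schwarz} gives
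\begin{equation}\label{near}
|\varphi_i(v)|\le\exp\big(-e^{\,n^\theta/4-Ct(v)}\big).
\end{equation}
As $|\varphi_i|$ is $\Delta_i$-invariant, we may assume that $v$ is chosen as in Lemma \ref{reduction}, applied to $\Delta_i$ and $G(\QQ)\cap u_iK_0u_i^{-1}$. Then the distance in $S(\CC)$ between $[vx,u_i]$ and $[x,u_i]$ is at least $c\,t(v)-C$. So Lemma \ref{metrics}(2) gives
\begin{equation}\label{far}
|\varphi_i(v)|\le C\exp\big(-ce^{\,c\,t(v)}\big).
\end{equation}
Use \eqref{near} when the term $Ct(v)$ in it is at most $n^\theta/8$, and use \eqref{far} otherwise. In both cases, for $n_0$ large,
\[
\|\Theta(\pi_i(v))\|\le\exp\big(Cn_0^2-e^{\,cn^\theta}\big).
\]
This holds for all $i$ and $v$, and in particular on all of $\Sigma_{n+1}$. The lower bound in \eqref{liouville} for $\Sigma_{n+1}$ is at least $e^{-Cn^2}$. So once $n_0$ is large, independently of $n\ge n_0$, the section $\Theta$ vanishes on $\Sigma_{n+1}$.

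By induction $\Theta$ vanishes on every $\Sigma_n$. Letting $n\to\infty$ in \eqref{near} gives $\varphi_1=0$, contrary to Step 2.
\end{proof}

\subsection{The main theorem}\label{conclusion}
We now drop Assumption \ref{standing}.

\begin{thm}\label{mainthm}
Let $(G,X)$ be a Shimura datum with $Z_G(\QQ)$ discrete in $Z_G(\A_f)$, and let $x\in X$ be algebraic, with Mumford--Tate group $M$. Let $F$ be a totally real number field, $\lambda$ a place of $F$ above a prime $\ell$, and $H\subset G_F$ an algebraic subgroup. Then $\rho_{x,\ell}$ maps an open subgroup of $\Gamma_k$ into $H(F_\lambda)$ if and only if $M_F\subset H$.
\end{thm}

\begin{proof}
The ``if'' direction was recalled in \S\ref{galois}. For the converse, the same discussion allows us to replace $G$ by $M$, and $H$ by the identity component of $H\cap M_F$. We enlarge $k$ freely. It suffices to show that $H$ surjects onto both $M_F^{\ab}$ and $M_F^{\ad}$.

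Let $\mu$ be the Hodge cocharacter of $x$. The reciprocity morphism $\Res_{k/\QQ}\mathbb G_m\to M^{\ab}$ is surjective, because its image is a $\QQ$-subtorus containing the image of $\mu$. By the definition of the canonical model for a torus, the image of $\rho_{x,\ell}$ in $M^{\ab}(\QQ_\ell)$ contains the image under this morphism of an open subgroup of $(\mathcal O_k\otimes\ZZ_\ell)^\times$. It is therefore Zariski-dense, and $H$ surjects onto $M_F^{\ab}$.

Suppose that the image of $H$ in $M_F^{\ad}$ is proper. Divide both groups by the largest normal subgroup of $M_F^{\ad}$ contained in this image. We obtain a nontrivial adjoint group $\bG$ and a connected subgroup $\bH$ that contains no nontrivial normal subgroup of $\bG$, even after extension of scalars. By weak approximation and Krasner's lemma, any finite extension of $F_\lambda$ is a completion of a totally real extension of $F$. So we may assume that $\bG$, $\bH$ and a maximal torus of $\bG$ containing a maximal torus of $\bH$ are all split over $F_\lambda$.

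Put $G'=\Res_{F/\QQ}\bG$. The surjection $M_F\to\bG$ corresponds to a homomorphism $M\to G'$. Let $x'$ be the image of $x$, and let $X'$ be its $G'(\RR)$-conjugacy class. The group $G'_\RR$ is a product of direct factors of $M^{\ad}_\RR$, and the components of $x'$ are projections of $x$. Furthermore $x'$ is nontrivial on every $\QQ$-simple factor of $G'$, since $M$ maps nontrivially to each of them. Thus $(G',X')$ is a Shimura datum. The point $x'$ is algebraic, and its Mumford--Tate group is the image of $M$, so Assumption \ref{standing} holds for $(G',X')$ and $x'$. By functoriality, $\rho_\lambda$ is the image of $\rho_{x,\ell}$ in $\bG(F_\lambda)$, so it takes values in $\bH(F_\lambda)$.

If $\bH$ is a torus, this contradicts Proposition \ref{toral}. If $\bH$ is reductive and not a torus, let $\bN$ be the simply connected cover of its derived group. If $\bH$ is not reductive, let $\bN$ be the centre of its unipotent radical. In these two cases $\bN\to\bG$ is admissible with image normal in $\bH$, and we contradict Proposition \ref{key}.
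\end{proof}

Every algebraic subgroup of $G_{\Qtr}$ is defined over a totally real number field, so Theorem \ref{introthm} follows.

\begin{proof}[Proof of Corollary \ref{introcor}]
For (1), apply the theorem to the stabilizer of the vector or of the subspace. The $M_x$-invariant vectors of $V$ are the Hodge classes, and the $M_x$-stable subspaces are the sub-Hodge structures.

For (2), apply it to the point $(x,x')$ of $(G\times G,X\times X)$, with $H$ the graph of conjugation by $g$. The Mumford--Tate group $M$ of $(x,x')$ lies in this graph. Extending scalars along $\Qtr\subset\RR$ gives $x'=gx$. Moreover the two representations of $M$ on $V$ become isomorphic over $\Qtr$, so they are isomorphic over $\QQ$.
\end{proof}

\begin{rmk}\label{obstruction}
The restriction on the field of definition of $H$ enters in two places. We need $F$ to be totally real so that $\Res_{F/\QQ}\bG$ carries a Shimura datum. More seriously, we need $\bN$ to be defined over $F$, and not just over $F_\lambda$, in Equation \eqref{hecke}. For a subgroup defined only over $F_\lambda$, the sets $\Sigma_n$ are still Galois-stable and of size independent of $m$, and Lemma \ref{forms} still holds. But nothing confines the $\Sigma_n$ to finitely many real orbits that are independent of $m$, and Step 4 has no substitute. This is the obstruction to proving the full Mumford--Tate conjecture by the present method.
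\end{rmk}

\begin{thebibliography}{BDGP96}

\bibitem[And92]{And} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[BST24]{BST} B.~Bakker, A.~N. Shankar, and J.~Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.

\bibitem[BDGP96]{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain, and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem[Bor69]{Bor} A.~Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem[CK16]{CK} A.~Cadoret and A.~Kret, \emph{Galois-generic points on Shimura varieties}, Algebra Number Theory \textbf{10} (2016), 1893--1934.

\bibitem[CC85]{CC} D.~V. Chudnovsky and G.~V. Chudnovsky, \emph{Pad\'e approximations and Diophantine geometry}, Proc. Nat. Acad. Sci. U.S.A. \textbf{82} (1985), 2212--2216.

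\bibitem[Com19]{Com} J.~Commelin, \emph{The Mumford--Tate conjecture for products of abelian varieties}, Algebr. Geom. \textbf{6} (2019), 650--677.

\bibitem[DN06]{DN} C.~M. Dawson and M.~A. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf. Comput. \textbf{6} (2006), 81--95.

\bibitem[Del79]{Del} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. XXXIII, Part 2, Amer. Math. Soc., 1979, 247--289.

\bibitem[DLLZ23]{DLLZ} H.~Diao, K.-W. Lan, R.~Liu, and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023), 483--562.

\bibitem[Fal83]{Fal} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[HKKP25]{HKKP} J.~Huryn, K.~S. Kedlaya, C.~Klevdal, and S.~Patrikis, \emph{Compatibility of $F$-isocrystals on adjoint Shimura varieties}, arXiv:2505.04492.

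\bibitem[KP23]{KP} C.~Klevdal and S.~Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on adjoint Shimura varieties}, arXiv:2303.03863.

\bibitem[Kos15]{Kos} T.~Koshikawa, \emph{On heights of motives with semistable reduction}, arXiv:1505.01873.

\bibitem[Mil83]{Mil} J.~S. Milne, \emph{The action of an automorphism of $\mathbf C$ on a Shimura variety and its special points}, Arithmetic and geometry, Vol.~I, Progr. Math. 35, Birkh\"auser, 1983, 239--265.

\bibitem[Mum77]{Mum} D.~Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. \textbf{42} (1977), 239--272.

\bibitem[Pat25]{Pat} S.~Patrikis, \emph{Compatibility of canonical $\ell$-adic local systems on Shimura varieties, II}, arXiv:2504.00305.

\bibitem[PST21]{PST} J.~Pila, A.~N. Shankar, and J.~Tsimerman, \emph{Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture}, with an appendix by H.~Esnault and M.~Groechenig, arXiv:2109.08788.

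\bibitem[Pin90]{Pink90} R.~Pink, \emph{Arithmetical compactification of mixed Shimura varieties}, Bonner Math. Schriften 209, 1990.

\bibitem[Pin98]{Pink98} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998), 187--237.

\bibitem[PR94]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[RC22]{RC} J.~E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[UY13]{UY} E.~Ullmo and A.~Yafaev, \emph{Mumford--Tate and generalised Shafarevich conjectures}, Ann. Math. Qu\'e. \textbf{37} (2013), 255--284.

\bibitem[XY26]{XY} J.~Xie and Z.~Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.

\end{thebibliography}

\end{document}
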